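\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\diff}{\mathrm d}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Winding Families of Symplectic Forms and the Topological K3 Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

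\begin{abstract}
A winding family on a 4-manifold with $b^+=3$ is a family of symplectic forms, parametrised by a closed surface, whose classes wrap non-trivially around the positive cone. T.-J.~Li proposed such families as a route to the conjecture that a closed symplectic 4-manifold with $c_1=0$ and $b_1=0$ is a K3 surface. We prove that a closed minimal 4-manifold with $b_1=0$ which carries a winding family is simply connected. It follows that it is homeomorphic to a K3 surface.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a closed, connected, oriented smooth 4-manifold, and symplectic forms induce the given orientation. When $b^+(X)=3$, the positive cone
\[
\cP=\{a\in H^2(X;\R): a^2>0\}
\]
is homotopy equivalent to $S^2$. A \emph{winding family} on $X$ is a smooth family of symplectic forms $\omega_s$, parametrised by a closed connected oriented surface $S$, for which the map $S\to\cP$, $s\mapsto[\omega_s]$, has non-zero degree. The model is the sphere of K\"ahler forms of a hyperk\"ahler metric. The name comes from \cite{Li2}, where $S$ is a sphere and such families are put forward as a way to attack the following conjecture.

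\begin{conjecture}\label{conj}
A closed symplectic 4-manifold with $c_1=0$ and $b_1=0$ is diffeomorphic to a K3 surface.
\end{conjecture}

This is unknown even with ``homeomorphic'' in place of ``diffeomorphic''. Morgan and Szab\'o \cite{MSz} proved the topological statement for simply connected manifolds. By work of Bauer \cite{Ba} and Li \cite{Li1}, any manifold as in Conjecture~\ref{conj} has the intersection form of K3 and has no non-trivial finite covers (see also \cite{FV}). So the topological problem is to exclude an infinite fundamental group without finite quotients.

Li's proposal \cite[Section 7.4.1]{Li2} is to apply the wall-crossing formula of \cite{LL} to a winding family, and to turn the resulting Seiberg--Witten solutions into tori using Taubes's theorem \cite{T2}. This raises the question of whether a winding family does force $X$ to be a K3 surface. So far it has been answered for \emph{linear} families $\omega_s=\sum s_i\omega_i$, $s\in S^2\subset\R^3$, that is, for hypersymplectic triples. There the question goes back to Donaldson \cite[Question 3]{Don}, and the recent preprint \cite{OAI} shows that $X$ is diffeomorphic to K3 or to $T^4$. That argument relies on linearity: two of the three forms vanish on every holomorphic curve, and this controls both the parameter at which a curve occurs and the ways in which it can split.

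We answer the question in the topological category for arbitrary families.

\begin{theorem}\label{main}
Let $X$ be a closed minimal symplectic 4-manifold with $b_1=0$ and $b^+=3$ which carries a winding family. Then $X$ is simply connected, and it is homeomorphic to a K3 surface.
\end{theorem}

The proof does not construct an elliptic fibration. For a non-linear family the curves in a given class are holomorphic for different almost complex structures, so they have no reason to be disjoint. Fix a class $e\neq0$ of square zero and suppose first that no curve in the class $\pm e$ contains a $(-2)$-sphere. Wall-crossing then gives curves of arithmetic genus one which sweep out $X$ with non-zero degree. Following them around loops, we find that the image in $\pi_1(X)$ of the fundamental group of such a curve is virtually central. Intersecting with a second curve, in a suitable cover, shows that $\pi_1(X)$ is abelian and hence trivial. The use of a spinor vanishing at a marked point follows \cite{T2,OAI}, and the covering argument is in the spirit of Nori \cite{No}.

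The assumption on $(-2)$-spheres cannot be arranged by a small perturbation, because these spheres occur stably in 2-parameter families. We remove it by flopping the offending spheres in $S\times X$. This makes the bundle non-trivial, but comparing the forms $\omega_s$ with $-\omega_s$ still produces curves. Families built from the resolution of a node were studied with Seiberg--Witten theory by Kronheimer \cite{Kr} and Smirnov \cite{Sm}, for other purposes.

Theorem~\ref{main} falls short of Conjecture~\ref{conj} in two ways. We do not determine the smooth structure of $X$, and we do not prove that a winding family always exists.

\section{Curves of Square Zero in a Winding Family}

Let $X$ be as in Theorem~\ref{main} and put $G=\pi_1(X)$. We identify homology and cohomology by Poincar\'e duality. The canonical class $K$ of $\omega_s$ does not depend on $s$.

We use the following results of Taubes \cite{T1,T2} for $b^+>1$. If $K\neq0$ then $K\cdot[\omega]>0$. If $X$ is minimal then $K^2\geq0$. If $K=0$ then the canonical spin$^c$ structure is the only one with non-zero Seiberg--Witten invariant. We also use the theorem of Bauer and Li \cite{Ba,Li1} that $K=0$ implies $b^+\leq3$.

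\begin{lemma}\label{topology}
We have $K=0$, the intersection form of $X$ is that of a K3 surface, and $G$ has no proper subgroup of finite index.
\end{lemma}

\begin{proof}
Suppose $K\neq0$. Then $K^2\geq0$ and $K\cdot[\omega_s]>0$ for all $s$. So there is a real class $a$ near $K$ with $a^2>0$ and $a\cdot[\omega_s]>0$ for all $s$. The segments from $[\omega_s]$ to $a$ lie in $\cP$, so the family has degree zero, a contradiction.

Thus the intersection form is even and $2\chi+3\tau=0$, where $\tau$ is the signature. The latter identity reads $\tau=4b_1-4-4b^+$. This gives $\tau=-16$, which determines the form. A connected cover of finite degree $k$ is symplectic with $K=0$, so the same identity and $b^+\leq3$ give $-16k\geq-16$. Hence $k=1$.
\end{proof}

We will need families which are not quite products.

\begin{definition}\label{bundle}
A \emph{winding bundle} is a smooth fibre bundle $\cX\to S$ over a closed connected oriented surface, with smoothly varying symplectic forms $\omega_s$ and compatible almost complex structures $J_s$ on the fibres $X_s$, such that the following hold.
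\begin{enumerate}
\item There are finitely many distinct points $s_i\in S$, embedded spheres $C_i\subset X$ and $C_i'\subset X_{s_i}$, and an identification over $S$
\[
\cX\setminus\bigcup C_i'=(S\times X)\setminus\bigcup\,\{s_i\}\times C_i.
\]
\item The fibres have $K=0$, and $s\mapsto[\omega_s]\in\cP$ has non-zero degree.
\end{enumerate}
\end{definition}

Every loop in $S$ can be moved off the points $s_i$. So parallel transport identifies each $H^2(X_s)$ with $H^2(X)$ unambiguously, which gives (2) its meaning. The removed spheres have codimension four, so $\pi_1(\cX)=\pi_1(S)\times G$ and $H^2(\cX;\Z)=H^2(S\times X;\Z)$. Write $\widetilde\cX\to\cX$ for the cover with group $G$. For a subgroup $\Lambda\leq G$, the bundle $\Lambda\backslash\widetilde\cX\to S$ has fibre $X_\Lambda=\Lambda\backslash\widetilde X$, and in the same way the homology of every fibre is identified with $H_*(X_\Lambda)$.

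Each $x\in X\setminus\bigcup C_i$ gives a constant section $\sigma_x$ of $\cX$. We fix one and call it $\sigma$. We also fix a Riemannian metric on $\cX$, lift it to $\widetilde\cX$, and write $N_\epsilon$ for $\epsilon$-neighbourhoods.

\begin{lemma}\label{onto}
Let $Z$ be a closed connected oriented 4-manifold, and let $f\colon Z\to\cX$ have non-zero intersection number with $\sigma$. Then $\pi_1(Z)\to G$ is surjective.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the image and lift $f$ to $\Lambda\backslash\widetilde\cX$. The preimage of $\sigma$ consists of one section for each coset of $\Lambda$. Since $\pi_1(X\setminus\bigcup C_i)\to G$ is onto, moving $x$ around loops shows that these sections are all homotopic. So they all have the same, non-zero, intersection number with the lift of $f$. A compact set meets only finitely many of them. Hence $\Lambda$ has finite index, and $\Lambda=G$ by Lemma~\ref{topology}.
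\end{proof}

A \emph{curve} is a finite sum $\sum a_jD_j$ of distinct irreducible $J_s$-holomorphic curves in one fibre, with positive integer coefficients. It is an \emph{$e$-curve} if its class is $e$. We refer to \cite{MS} for compactness, transversality, positivity of intersections and the adjunction formula. Since $K=0$, adjunction shows that an irreducible curve of negative square is an embedded sphere of square $-2$. It also shows that an irreducible curve of square zero is an embedded torus, a sphere with one node, or a sphere with one cusp. We call these last three \emph{null curves}.

Let $e\in H^2(X;\Z)$ be non-zero with $e^2=0$, and let $E\to\cX$ be a Hermitian line bundle with class $e$ on the fibres. Write $\mathcal K$ for the vertical canonical bundle. There is a vertical spin$^c$ structure $\mathfrak s_E$ with positive spinor bundle $E\oplus\mathcal K^{-1}E$. On each fibre, consider the Seiberg--Witten equations for the metric $\omega_s(\cdot,J_s\cdot)$ with Taubes's perturbation, whose leading term is a fixed multiple of $r\omega_s$. As in \cite{T2}, write the spinor as $\sqrt r(\alpha,\beta)$.

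\begin{theorem}[Taubes {\cite[Theorem 1.3 and Section 4]{T2}}]\label{taubes}
Given $\epsilon>0$, the following holds for all large $r$. For every solution, on any fibre, there is an $e$-curve whose support $\Sigma\subset\cX$ satisfies
\[
\Sigma\subset N_\epsilon\big(\alpha^{-1}(0)\big),\qquad \{|\alpha|\leq 3/4\}\subset N_\epsilon(\Sigma).
\]
\end{theorem}

Taubes states this for a sequence of solutions on a single manifold. His constants depend only on $e\cdot[\omega]$ and on bounds for the geometry, so the result holds over a compact family. It is used in that form in \cite{Kr,OAI}.

\begin{proposition}\label{sweep}
After replacing $e$ by $-e$ if necessary, the following holds. For every $\epsilon>0$ there are a closed oriented surface $M$, a smooth map $p\colon M\to S$, a Hermitian line bundle $\cE\to p^*\cX$ and a continuous section $\alpha$ of $\cE$ such that
\begin{enumerate}
\item $\cE$ has non-zero degree along the section $p^*\sigma$;
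\item for each $m\in M$, the set $Y_m=\{x\in X_{p(m)}:|\alpha(m,x)|\leq1/2\}$ is at Hausdorff distance less than $\epsilon$ from the support of an $e$-curve.
\end{enumerate}
\end{proposition}

\begin{proof}
A family of perturbations with no reducible solutions determines a \emph{chamber} $\phi$, which is a homotopy class of unit sections of the bundle of self-dual harmonic forms. Projection to a fixed maximal positive subspace of $H^2(X;\R)$ trivialises this bundle, so chambers are classified by their degree.

For a generic perturbation in the chamber $\phi$, the parametrised moduli space $p\colon M\to S$ of $\mathfrak s_E$ is closed and oriented, of dimension $e^2+2=2$. The component $\alpha$ of the spinor is a section of the universal line bundle $\cE\to p^*\cX$. Let $n(E,\phi)$ be the degree of $\cE$ along $p^*\sigma$. The degree of $p$ is, up to sign, the ordinary Seiberg--Witten invariant of $\mathfrak s_E$ on $X$. It vanishes because $K=0$ and $e\neq0$. So $n(E,\phi)$ is unchanged if $\cE$ is twisted by a line bundle from $S$.

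Here $b_1=0$ and the Dirac operator has complex index $(4e^2-\tau)/8=2$. In this situation the wall-crossing formula for families \cite{LL,BK} says
\begin{equation}\label{wall}
n(E,\phi)-n(E,\phi')=\pm(\deg\phi-\deg\phi').
\end{equation}
(A generic homotopy of perturbations meets the wall in $\deg\phi-\deg\phi'$ points, counted with sign. Each contributes a boundary component $\C P^1$ on which $\cE$ has degree $\pm1$.)

Put $E'=\mathcal KE^{-1}$. It has class $-e$ on the fibres, and $\mathfrak s_{E'}$ is conjugate to $\mathfrak s_E$. Conjugation identifies the moduli space for $(E',\phi)$ with that for $(E,-\phi)$, and identifies $\mathcal K\cE'^{-1}$ with $\cE$. Along $p^*\sigma$ the factor $\mathcal K$ comes from $S$, so
\begin{equation}\label{conjugate}
n(E,-\phi)=\pm n(E',\phi).
\end{equation}

For large $r$, Taubes's perturbation lies in the same chamber $\phi$ for both $E$ and $E'$, and $|\deg\phi|$ is the absolute value of the degree of $s\mapsto[\omega_s]$. The antipodal map of $S^2$ has degree $-1$. So \eqref{wall} and \eqref{conjugate} give
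\[
n(E,\phi)\pm n(E',\phi)=\pm2\deg\phi\neq0.
\]
Exchanging $E$ and $E'$ if necessary, we obtain (1).

For (2), fix $r$ so large that Theorem~\ref{taubes} holds with $\epsilon/2$, and then make the additional generic perturbation small. By compactness, every perturbed solution is then uniformly close, up to gauge, to an unperturbed solution on a nearby fibre. The two inclusions in Theorem~\ref{taubes} give (2).
\end{proof}

\begin{definition}
A tamed almost complex structure on $X$ with $K=0$ is \emph{broken for $e$} if some $e$-curve or $(-e)$-curve has a component of negative square. A winding bundle is \emph{unbroken for $e$} if none of its fibres is broken for $e$.
\end{definition}

\begin{lemma}\label{broken}
Let $J$ be tamed, with $K=0$.
\begin{enumerate}
\item If $J$ is not broken for $e$, the components of any $(\pm e)$-curve are pairwise disjoint null curves.
\item If $J$ is a smooth limit of structures broken for $e$, then $J$ is broken for $e$.
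\end{enumerate}
\end{lemma}

\begin{proof}
For (1), every term of $0=e^2=\sum a_ja_k\,D_j\cdot D_k$ is non-negative, and so vanishes.

For (2), a form taming $J$ tames the nearby structures and bounds the areas of their $(\pm e)$-curves. Along a subsequence, a $(-2)$-sphere in such a curve converges, and so does the rest of the curve. The limit of the spheres has square $-2$. By positivity of intersections it has a component of negative square.
\end{proof}

\begin{remark}
A generic $J$ has no $(-2)$-spheres, but in a generic 2-parameter family they appear at isolated parameters. At such a parameter an $e$-curve could be, for instance, the disjoint union of a $(-2)$-sphere and a curve of genus two. Curves of this kind can pass through a generic point, and they give no control on $G$.
\end{remark}

\begin{example}
Donaldson \cite[Question 3]{Don} also asks about \emph{pairs} of closed 2-forms $\omega_1,\omega_2$ all of whose non-zero combinations are symplectic. Suppose that a closed 4-manifold with $b_1=0$ has such a pair, and that the loop $\cos\theta\,\omega_1+\sin\theta\,\omega_2$ bounds a disc of symplectic forms. Then $b^+\geq2$, and $2K=0$ because $\omega_1$ deforms to $-\omega_1$. The results quoted above give $K=0$, so the manifold is minimal, and $b^+=3$ since $b^+$ is odd. The disc and its negative form a sphere of symplectic forms whose period map is odd, and so has odd degree by Borsuk's theorem. By Theorem~\ref{main}, the manifold is homeomorphic to a K3 surface.
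\end{example}

\section{The fundamental group}

\subsection{Neighbourhoods of null curves}

Let $\cX$ be a winding bundle. A null curve $D\subset X_s$ has arbitrarily small open neighbourhoods $U\subset X_s$ which deformation retract onto it, by the local description of singularities in \cite{MW}. Trivialise $\cX$ over a disc $V$ containing $s$. We call $V\times U$ a \emph{tube}.

A \emph{lifted curve} or \emph{lifted tube} is a component of the preimage in $\widetilde\cX$ of a null curve or a tube. Its stabiliser in $G$ is a quotient of $\Z^2$. Two lifted curves are \emph{adjacent} if they lie in a common lifted tube, and \emph{equivalent} if they are joined by a chain of adjacent ones. Recall that two subgroups are commensurable if their intersection has finite index in both.

\begin{lemma}\label{tubes}
Equivalent lifted curves have commensurable stabilisers. If $\Lambda\leq G$ meets these stabilisers in subgroups of finite index, then the images of the two curves in $\Lambda\backslash\widetilde\cX$ are compact, and their classes in $H_2(X_\Lambda;\Q)$ are non-zero multiples of each other.
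\end{lemma}

\begin{proof}
It suffices to treat adjacent curves. Let $V\times U$ be the tube, and let $\widehat U\to U$ be any connected cover. We claim that the intersection form on $H_2(\widehat U;\Q)$ is negative definite if the cover is infinite, and is negative semi-definite with one-dimensional kernel if the cover is finite.

If $U$ retracts onto a torus, then $H_2(\widehat U;\Q)$ is zero in the first case and is spanned by a class of square zero in the second. If $U$ retracts onto a nodal sphere, a non-trivial cover is a neighbourhood of an infinite chain or of a cycle of $(-2)$-spheres. If $U$ retracts onto a cuspidal sphere, it is simply connected. The claim follows in each case.

Now let $D'\subset U$ be a null curve in a fibre over $V$. Any compact component of its preimage in $\widehat U$ has square zero. It is non-zero in rational homology, because it has positive area. By the claim, $D'$ cannot lift to an infinite cover of $U$. So $\pi_1(D')$ has image of finite index in $\pi_1(U)$. Thus the stabiliser of each of our two lifted curves has finite index in the stabiliser $A$ of the lifted tube, which proves the first assertion.

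For the second, take $\widehat U$ to be the finite cover corresponding to $\Lambda\cap A$. The two curves give non-zero classes of square zero in $H_2(\widehat U;\Q)$. Both span the kernel of the intersection form, and we push them forward to $X_\Lambda$.
\end{proof}

\subsection{Simple connectivity when no fibre is broken}

\begin{lemma}\label{translates}
Suppose that $\cX$ is unbroken for a non-zero class $e$ of square zero. Then there is a lifted curve which is equivalent to all of its $G$-translates.
\end{lemma}

\begin{proof}
Choose the sign of $e$ as in Proposition~\ref{sweep}. Let $\cS$ be the set of supports of $e$-curves in all fibres. By Gromov compactness, $\cS$ is compact in the Hausdorff metric. By Lemma~\ref{broken}(1), each $\Sigma\in\cS$ lies in a union of disjoint tubes. So there is $\epsilon>0$ such that, for every $\Sigma\in\cS$, the set $N_{3\epsilon}(\Sigma)$ lies in a union of disjoint tubes.

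Apply Proposition~\ref{sweep} with this $\epsilon$. Approximate $\alpha$ to within $1/2$ by a smooth section transverse to zero. Its zero set is a closed oriented 4-manifold in $p^*\cX$ which has non-zero intersection number with $p^*\sigma$. Let $Z$ be a component with the same property. The natural map $Z\to\cX$ has non-zero intersection number with $\sigma$. By Lemma~\ref{onto}, the pull-back $\widetilde Z\to Z$ of $\widetilde\cX\to\cX$ is connected.

A point of $\widetilde Z$ is a pair $(m,\tilde x)$, where $\tilde x$ lies over a point $x\in Y_m$. Say that a lifted curve is \emph{close to} $(m,\tilde x)$ if it passes within $\epsilon$ of $\tilde x$ and covers a component of some $\Sigma\in\cS$ at Hausdorff distance less than $\epsilon$ from $Y_m$. By Proposition~\ref{sweep}(2), every point of $\widetilde Z$ has a lifted curve close to it.

Fix $(m,\tilde x)$ and such a $\Sigma$, and let $W$ be a union of disjoint tubes containing $N_{3\epsilon}(\Sigma)$. The ball of radius $2\epsilon$ about $\tilde x$ lies over $W$, and hence in a single component $\widetilde W$ of the preimage of $W$. If $(m',\tilde x')$ is near enough to $(m,\tilde x)$, then $Y_{m'}\subset N_\epsilon(Y_m)$ and $d(\tilde x,\tilde x')<\epsilon$. Any lifted curve close to $(m',\tilde x')$ then lies over $N_{3\epsilon}(\Sigma)$ and meets that ball, so it lies in $\widetilde W$.

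It follows that the equivalence class of a close curve is a well-defined, locally constant and $G$-equivariant function on $\widetilde Z$. Since $\widetilde Z$ is connected, this function is constant.
\end{proof}

\begin{proposition}\label{trivial}
Suppose that for every non-zero $e\in H^2(X;\Z)$ with $e^2=0$ there is a winding bundle which is unbroken for $e$. Then $G$ is trivial.
\end{proposition}

\begin{proof}
Take one such bundle. Let $\widetilde D$ be given by Lemma~\ref{translates}, with image $D\subset X_s$ and stabiliser $A$. We identify $X_s$ with $X$ by parallel transport.

We first show that a subgroup of finite index in $A$ is central in $G$. By Lemma~\ref{tubes}, $A$ is commensurable with each of its conjugates. So conjugation defines a homomorphism $G\to\GL(A\otimes\Q)$. Finitely generated linear groups are residually finite, by Malcev's theorem, so this homomorphism is trivial by Lemma~\ref{topology}. Let $k$ be the order of the torsion subgroup of $A$. For $g\in G$ and $a\in A\cap g^{-1}Ag$, the element $gag^{-1}a^{-1}$ of $A$ is torsion, and so $g$ commutes with $a^k$. Applying this to a finite set of generators of $G$ gives a central subgroup $A'$ of finite index in $A$.

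Next we find a surface which meets $D$. The integral classes of square zero span $H_2(X;\Q)$, by Lemma~\ref{topology}. By Proposition~\ref{sweep} and Lemma~\ref{broken}(1), each of them is, up to sign, a sum of classes of null curves. Since $[D]\neq0$, there is a map $f\colon F\to X$ from a sphere or a torus with $f_*[F]\cdot[D]\neq0$. Let $\Lambda\leq G$ be generated by $A'$ and $f_*\pi_1(F)$. This group is abelian, and $f$ lifts to a map $\hat f\colon F\to X_\Lambda$.

Suppose that $\Lambda$ has infinite index. The components $D_j$ of the preimage of $D$ in $X_\Lambda$ are the images of the translates $g\widetilde D$. The central subgroup $A'\leq\Lambda$ has finite index in each stabiliser $gAg^{-1}$. By Lemma~\ref{tubes}, the $D_j$ are compact and their classes are non-zero multiples of one another. Since they are compact and the cover is infinite, there are infinitely many of them, and one of them misses $\hat f(F)$. Therefore $\hat f_*[F]\cdot[D_j]=0$ for every $j$. This contradicts
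\[
\sum_j\hat f_*[F]\cdot[D_j]=f_*[F]\cdot[D]\neq0.
\]

So $\Lambda$ has finite index, and $G=\Lambda$ by Lemma~\ref{topology}. A finitely generated abelian group with no proper subgroup of finite index is trivial.
\end{proof}

It remains to construct unbroken bundles.

\subsection{The flop and its effect on a broken fibre}\label{flop}

We recall the flop of Atiyah \cite{At}; see also \cite{BR}. Let
\[
Q=\{(u,v,w,t)\in\C^4: uv=w^2-t^2\},
\]
and let $Q_\pm$ be its blow-ups along $\{u=0,\ w=\pm t\}$. These are smooth quasi-projective threefolds with the following properties.
\begin{itemize}
\item The exceptional set is a rational curve $C_\pm$ with normal bundle $\mathcal O(-1)^{\oplus2}$, and $Q_+\setminus C_+=Q_-\setminus C_-$.
\item The function $t\colon Q_\pm\to\C$ is a submersion. In both cases the central fibre is the minimal resolution $Q_0$ of $\{uv=w^2\}$, whose only compact curve is the exceptional $(-2)$-sphere. The map $t\mapsto-t$ induces an isomorphism $Q_+\to Q_-$ which is the identity on $Q_0$.
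\item Let $\cD_+$ be a bundle with fibre $X$ over a disc in the $t$-plane which contains a neighbourhood of $C_+$ in $Q_+$. Replacing this by the corresponding neighbourhood of $C_-$ gives a bundle $\cD_-$ with the same fibres. Parallel transport to the central fibre in $\cD_+$ and in $\cD_-$ differ on homology by the reflection
\[
R(a)=a+(a\cdot\delta)\delta,
\]
where $\delta$ is the class of the $(-2)$-sphere.
\end{itemize}

\begin{lemma}\label{reflect}
Let $J$ be tamed, with $K=0$, and suppose that its only irreducible rational curve is a $(-2)$-sphere $C$, of class $\delta$. If $J$ is broken for $e$, then it is not broken for $R(e)$.
\end{lemma}

\begin{proof}
Suppose that a class $c$ of square zero is represented by a curve $B+aC$, where $a\geq1$ and $B$ does not contain $C$. Put $k=-c\cdot\delta$. All components of $B$ have non-negative square, so
\[
0\leq B^2=2a(k-a),\qquad 0\leq B\cdot\delta=2a-k.
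\]
That is,
\begin{equation}\label{multiplicity}
1\leq a\leq-c\cdot\delta\leq2a.
\end{equation}

Changing the sign of $e$ if necessary, we have such a curve $B+aC$ for $c=e$. With $k=-e\cdot\delta>0$ we have $R(e)=e-k\delta$ and $R(e)\cdot\delta=k$. By \eqref{multiplicity}, no $R(e)$-curve contains $C$.

Suppose that $-R(e)$ is represented by $B'+a'C$ with $a'\geq1$, where $B'$ does not contain $C$. By \eqref{multiplicity}, both $a$ and $a'$ are at least $k/2$. Adding the two curves gives
\[
[B]+[B']+(a+a'-k)\delta=0.
\]
Pairing with a taming form shows that $B$ is empty. Then $e=a\delta$, which contradicts $e^2=0$.
\end{proof}

\subsection{Removing the broken fibres}

\begin{proposition}\label{unbreak}
For every non-zero $e\in H^2(X;\Z)$ with $e^2=0$ there is a winding bundle which is unbroken for $e$.
\end{proposition}

\begin{proof}
Start with the given winding family on $S\times X$ and choose the compatible structures $J_s$ generically. Since $K=0$, an unparametrised simple sphere has index $-2$. So simple spheres form a regular moduli space of dimension $0$ in the family, while pairs of distinct simple spheres in one fibre have expected dimension $-2$ and do not occur.

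Let $J_{s_0}$ be broken for $e$. Its only irreducible rational curve is then a $(-2)$-sphere $C$, of class $\delta$. Suppose that $s_n\to s_0$ are broken parameters. They carry $(-2)$-spheres of bounded area, and a subsequence converges to a stable map with image $C$. Its class is a positive multiple of $\delta$ of square $-2$, so it equals $\delta$ and the convergence is smooth. Regularity of $C$ in the family forces $s_n=s_0$ for large $n$. Together with Lemma~\ref{broken}(2), this shows that there are finitely many broken parameters. It suffices to remove $s_0$ by a change over an arbitrarily small disc. Write $\omega=\omega_{s_0}$.

\smallskip
\emph{Step 1: making the central fibre standard near $C$.}
Choose K\"ahler forms $\kappa_\pm$ on $Q_\pm$, exchanged by $t\mapsto-t$, which give $C_\pm$ the area $[\omega]\cdot\delta$. The symplectic neighbourhood theorem identifies a neighbourhood $N$ of $C$ in $(X,\omega)$ with a neighbourhood of the exceptional sphere in $Q_0$. The space of $\omega$-compatible structures for which $C$ is holomorphic is contractible. So, after shrinking $N$, it contains a path $J^\lambda$, $\lambda\in[0,1]$, from $J_{s_0}$ to a structure $J^1$ which agrees on $N$ with that of $Q_0$.

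Choose $J^1$ generically outside $N$, and then the path generically away from $C$. Simple spheres other than $C$ have expected dimension $-1$ along the path. Hence $C$ is the only irreducible rational curve of every $J^\lambda$.

\smallskip
\emph{Step 2: two model discs.}
Let $\Delta$ be a small disc in the $t$-plane. Trivialising $Q_+$ near $C_+$ identifies a neighbourhood of $\{0\}\times C$ in $\cD_+=\Delta\times X$ with a neighbourhood of $C_+$. Let $\cD_-$ be the flop of $\cD_+$.

For small $t$ there are compatible pairs $(\omega_t^\pm,J_t^\pm)$ on the fibres of $\cD_\pm$ which equal $(\omega,J^1)$ at $t=0$, and which are induced by the K\"ahler structure of $Q_\pm$ on a fixed neighbourhood of $C_\pm$. Indeed, in a trivialisation of $\cD_\pm$ the restriction of $\kappa_\pm$ to a fibre has the form $\omega+\diff b_t$ near $C$, with $b_0=0$. We cut off $b_t$ to define $\omega_t^\pm$. We then patch the K\"ahler metric to $\omega(\cdot,J^1\cdot)$ and obtain $J_t^\pm$ by polar decomposition.

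\smallskip
\emph{Step 3: from the given family to $\cD_+$.}
The normal Cauchy--Riemann operator of $C$ acts on a line bundle of degree $-2$. For every $\lambda$ it is therefore injective, with a two-dimensional cokernel. Regularity of $C$ in a 2-parameter family means that the parameter directions map isomorphically onto this cokernel. This holds for the given family at $s_0$. It also holds for $J_t^+$, because $C_+$ has normal bundle $\mathcal O(-1)^{\oplus2}$.

Variations of $J^\lambda$ surject onto the cokernel, and $\GL^+(2,\R)$ is connected. So, if $t$ is a suitably oriented coordinate centred at $s_0$, there are compatible pairs $(\omega_t^\lambda,J_t^\lambda)$ with the following properties. They are the given family at $\lambda=0$, they are $(\omega_t^+,J_t^+)$ at $\lambda=1$, they equal $(\omega,J^\lambda)$ at $t=0$, and $C$ is regular in $t$ for each $\lambda$. The compactness argument used above for $s_n\to s_0$ now shows that, for small $\rho$, no $J_t^\lambda$ with $0<|t|\leq\rho$ is broken for $e$.

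\smallskip
\emph{Step 4: from $\cD_+$ to $\cD_-$.}
For $t\neq0$ the pairs $(\omega_t^\pm,J_t^\pm)$ live on the same manifold. Interpolate linearly between the two forms and between the two metrics, and apply polar decomposition. Near $C$ the two forms are K\"ahler for the same complex structure, so there the interpolating forms are K\"ahler and the complex structure does not change. Away from $C$, both pairs tend smoothly to $(\omega,J^1)$ as $t\to0$. So for small $t\neq0$ we obtain a path of compatible pairs. In a trivialisation of $\cD_-$, its almost complex structures tend smoothly to $J^1$ as $t\to0$, uniformly along the path.

In that trivialisation the class $e$ becomes $R(e)$. The structure $J^1$ may or may not be broken for $e$, and we distinguish the two cases.

If it is, then it is not broken for $R(e)$, by Lemma~\ref{reflect}. By Lemma~\ref{broken}(2), for small $\rho$ neither the fibres of $\cD_-$ over $|t|\leq\rho$ nor the interpolating structures over $|t|=\rho$ are broken for the transported class $e$. Replace the given family over $|t|\leq\rho$ by the union of three pieces: the cylinder $|t|=\rho$ from Step 3, the interpolating cylinder $|t|=\rho$, and $\cD_-$ over $|t|\leq\rho$.

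If $J^1$ is not broken for $e$, no flop is needed, and we cap the cylinder from Step 3 with $\cD_+$ over $|t|\leq\rho$.

In both cases we reparametrise radially so that the family is smooth across the joining circles. No fibre over the new disc is broken for $e$.

\smallskip
\emph{Step 5: the result is a winding bundle.}
The total space has been changed at most along $\{0\}\times C$, so Definition~\ref{bundle}(1) holds. The fibres still have $K=0$, by continuity. For small $\rho$, the classes of the symplectic forms over both the old and the new disc lie in a small convex neighbourhood of the segment from $[\omega]$ to $R[\omega]$. This segment lies in $\cP$, because
\[
\big([\omega]+\mu([\omega]\cdot\delta)\delta\big)^2=[\omega]^2+2\mu(1-\mu)([\omega]\cdot\delta)^2>0\qquad(0\leq\mu\leq1).
\]
So the degree of the family is unchanged.
\end{proof}

Propositions~\ref{unbreak} and~\ref{trivial} show that $X$ is simply connected. By Lemma~\ref{topology} and Freedman's classification \cite{Fr}, it is homeomorphic to a K3 surface. This proves Theorem~\ref{main}.

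\begin{thebibliography}{99}

\bibitem{At} M.~F. Atiyah, \emph{On analytic surfaces with double points}, Proc. Roy. Soc. London Ser. A \textbf{247} (1958), 237--244.

\bibitem{BK} D. Baraglia and H. Konno, \emph{On the Bauer--Furuta and Seiberg--Witten invariants of families of 4-manifolds}, J. Topol. \textbf{15} (2022), 505--586.

\bibitem{Ba} S. Bauer, \emph{Almost complex 4-manifolds with vanishing first Chern class}, J. Differential Geom. \textbf{79} (2008), 25--32.

\bibitem{BR} D. Burns and M. Rapoport, \emph{On the Torelli problem for K\"ahlerian K3 surfaces}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{8} (1975), 235--273.

\bibitem{Don} S.~K. Donaldson, \emph{Two-forms on four-manifolds and elliptic equations}, in Inspired by S.~S. Chern, World Scientific, 2006, 153--172.

\bibitem{Fr} M.~H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

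\bibitem{FV} S. Friedl and S. Vidussi, \emph{On the topology of symplectic Calabi--Yau 4-manifolds}, J. Topol. \textbf{6} (2013), 945--954.

\bibitem{Kr} P.~B. Kronheimer, \emph{Some non-trivial families of symplectic structures}, preprint, Harvard University.

\bibitem{Li1} T.-J. Li, \emph{Quaternionic bundles and Betti numbers of symplectic 4-manifolds with Kodaira dimension zero}, Int. Math. Res. Not. (2006), Art. ID 37385.

\bibitem{Li2} T.-J. Li, \emph{Symplectic Calabi--Yau surfaces}, in Handbook of Geometric Analysis, No.~3, International Press, 2010.

\bibitem{LL} T.-J. Li and A.-K. Liu, \emph{Family Seiberg--Witten invariants and wall crossing formulas}, Comm. Anal. Geom. \textbf{9} (2001), 777--823.

\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., American Mathematical Society, 2012.

\bibitem{MW} M.~J. Micallef and B. White, \emph{The structure of branch points in minimal surfaces and in pseudoholomorphic curves}, Ann. of Math. \textbf{141} (1995), 35--85.

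\bibitem{MSz} J.~W. Morgan and Z. Szab\'o, \emph{Homotopy K3 surfaces and mod 2 Seiberg--Witten invariants}, Math. Res. Lett. \textbf{4} (1997), 17--21.

\bibitem{No} M.~V. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{16} (1983), 305--344.

\bibitem{OAI} OpenAI, \emph{Deforming hypersymplectic four-manifolds to hyperk\"ahler triples}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Sm} G. Smirnov, \emph{From flops to diffeomorphism groups}, Geom. Topol. \textbf{26} (2022), 875--898.

\bibitem{T1} C.~H. Taubes, \emph{More constraints on symplectic forms from Seiberg--Witten invariants}, Math. Res. Lett. \textbf{2} (1995), 9--13.

\bibitem{T2} C.~H. Taubes, \emph{$\mathrm{SW}\Rightarrow\mathrm{Gr}$: from the Seiberg--Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. \textbf{9} (1996), 845--918; revised in Seiberg--Witten and Gromov invariants for symplectic 4-manifolds, International Press, 2000.

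\end{thebibliography}

\end{document}
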